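\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\Gr{\mathrm G}
\newcommand\D{\mathrm{D^b}}
\newcommand\Fr{\mathsf F}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Stab{Stab}
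\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Ch{Ch}
\DeclareMathOperator\St{St}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator*\Res{Res}

\title{Stringy K\"ahler Moduli and Stability Conditions\\
for Grassmannians and their Flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stringy K\"ahler moduli space of a variety is expected to parametrize
Bridgeland stability conditions, with derived symmetries arising as monodromy.
I prove this for all Grassmannian flops, recovering the window equivalences of
Donovan and Segal. For $\Gr(2,n)$ with $n$ odd, I show that the central charge
of quantum cohomology lifts to stability conditions over the whole K\"ahler
moduli space, joining large volume to a full exceptional collection. The proofs
combine Frobenius descent, twisted by the Steinberg module, with a maximum
principle.
\end{abstract}

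\section{Introduction}

Following Douglas and Bridgeland \cite{Br}, one expects each point of a stringy
K\"ahler moduli space (SKMS) to carry a stability condition whose central charge
is a period of the mirror. This picture has been established for $3$-fold flops
\cite{To,HW} and for the local projective plane \cite{BM}.

For quotients by nonabelian groups, the monodromy is much better understood than
the stability conditions. Donovan and Segal constructed window equivalences for
Grassmannian flops \cite{DS}, and Halpern-Leistner and Sam obtained groupoid
actions for quasi-symmetric representations \cite{HLS}. Donovan built such an
action for the Calabi--Yau sections of $\Gr(2,7)$ and their Pfaffian partners,
and asked whether the SKMS and its action can be recovered from stability
conditions \cite{Do}.

In this paper, I answer the corresponding question for every Grassmannian flop.
I then treat the Grassmannians $\Gr(2,n)$ themselves, for odd $n$, with all
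instanton corrections included. This covers the ambient space in \cite{Do}, but
I do not settle the question for the compact $3$-folds considered there.

\subsection{Flops}

Let $V$ and $S$ be complex vector spaces of dimensions $n$ and $k$, with
$0<k<n$. The stack
\[
\big[\Hom(S,V)\oplus\Hom(V,S)\,\big/\GL(S)\big]
\]
has open substacks $X_+$, where the first map is injective, and $X_-$, where the
second is surjective. These are Calabi--Yau vector bundles over $\Gr=\Gr(k,V)$
and $\Gr(k,V^\vee)$. Write $\pi\colon X_+\to\Gr$ for the projection, $S$ also for
the tautological bundle, and $\cO(1)=\det S^\vee$. Let
$\cD_\pm\subset\D(X_\pm)$ consist of the objects supported on the zero section.

For $m\in\Z$, the bundles $\Sigma^\mu S^\vee(m)$, with $\mu$ in the
$k\times(n-k)$ rectangle, sum to a tilting bundle on both $X_+$ and $X_-$.
Matching these gives the window equivalence
$\Psi^m\colon\cD_+\to\cD_-$ of \cite{DS}.

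\subsection{Central charges}

Let $x_1,\dots,x_k$ be the Chern roots of $S^\vee$, let $H$ be their sum, and put
$\Ch=\sum_j(2\pi i)^j\mathrm{ch}_j$. For $t\in\C$ set
\begin{equation}\label{eq.Z0}
Z^0_t(E)=\int_\Gr\Ch(E)\,e^{tH}\prod_{i<j}
\frac{e^{2\pi ix_i}-e^{2\pi ix_j}}{x_i-x_j}.
\end{equation}
Up to a constant factor and a shift of $t$, the map $Z^0_t\circ\pi_*$ is the Gamma
class central charge on $\cD_+$. For $\Gr$ itself, the central charge of quantum
cohomology \cite{Ir,GGI} is, up to a constant,
\begin{equation}\label{eq.Zinf}
Z^\infty_t(E)=\int_\Gr\widehat\Gamma_\Gr\Ch(E)\,J_\Gr(-t'H,-1),
\qquad t'=t+\pi i(k-1),
\end{equation}
where $J_\Gr$ is Givental's small $J$-function.

\subsection{Groupoid action}

The SKMS of the flop is the three-punctured sphere
$\cM=(\C-2\pi i\Z)/2\pi i\Z$, whose ends $\Re t\to\pm\infty$ correspond to
$X_\pm$. Its fundamental groupoid acts on $\cD_\pm$ as follows. Loops around the
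two ends act by line bundles, and the path from right to left across the segment
\[
\ell_m=\{t=i\theta\colon 0<\theta+2\pi m<2\pi\}
\]
acts by $\Psi^m$.

\begin{thm}[Theorem~\ref{thm.flop}]\label{key.flop}
There is a holomorphic map $\sigma\colon\widetilde\cM\to\Stab(\cD_+)$ from the
universal cover, with central charge $Z^0_t\circ\pi_*$, which is equivariant for
this action. Points of the zero section of $X_+$ are stable for $\Re t\gg0$. After
continuing across $\ell_m$ to $\Re t\ll0$ and applying $\Psi^m$, points of the
zero section of $X_-$ are stable.
\end{thm}

In particular, the Grassmannian twists of \cite{DS} are the monodromy of a family
of stability conditions around the third puncture.

\subsection{Mutations and quantum cohomology}

\begin{thm}[Theorem~\ref{thm.fano}]\label{key.fano}
Let $\Gr=\Gr(2,n)$ with $n$ odd. There is a holomorphic map
$\sigma\colon\C\to\Stab(\Gr)$, with central charge $Z^\infty_t$, such that:
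\begin{enumerate}\itemsep=0pt
\item[(a)] $\sigma_t=\sigma_{t+2\pi i}\otimes\cO(1)$.
\item[(b)] Skyscraper sheaves are stable for $\Re t\gg0$.
\item[(c)] Fix $\Im t$ outside a finite set modulo $2\pi$. For $\Re t\ll0$ the
stable objects are exactly the shifts of the members of a full exceptional
collection, which is a mutation of Kapranov's. Their phases move infinitely far
apart as $\Re t\to-\infty$.
\end{enumerate}
\end{thm}

Paths as in (c) are predicted by Halpern-Leistner's noncommutative minimal model
program \cite{HL}. The closest earlier result is due to Karube, Robotis and Zuliani
\cite{KRZ}. They construct such paths for Grassmannians, and can start them in the
geometric region after an isomonodromic deformation of the central charge.
Theorem~\ref{key.fano} uses the undeformed central charge, and lifts it at every
value of $t$.

\subsection{Method}

The starting point is Li's construction of stability conditions at large volume
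\cite{Li}, extended to arbitrary fields in \cite{LLL}. I shrink the volume by
Frobenius descent in characteristic $p$. Frobenius has been used for
Bogomolov--Gieseker inequalities, see \cite{LLPZ}. Crystalline differential
operators and translation functors are borrowed from \cite{BMR}, and were linked to
stability in \cite{ABM}. The return to characteristic zero, starting from a heart of
finite length, follows an idea of \cite{LLL}. The additions here are the Steinberg
twist, which allows the descent to be iterated, and a version of Hartogs' continuity
principle for stability conditions.

\subsection{Contents}

Section~\ref{sec.cols} treats exceptional collections. Section~\ref{sec.struct}
outlines the argument and proves the continuity principle.
Sections~\ref{sec.frob} and~\ref{sec.half} construct stability conditions over a
half-plane. Theorem~\ref{key.flop} is proved in Section~\ref{sec.groupoid}, and
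Theorem~\ref{key.fano} in Section~\ref{sec.quantum}.

\section{Exceptional collections}\label{sec.cols}

Put $D=\dim\Gr$, $N=\binom nk$, $Q=V/S$ and $\rho=(k-1,\dots,0)$. Stability
conditions are required to have the support property for the lattice $K(\Gr)$.
Given a norm, the \emph{support constant} is the supremum of $\|E\|/|Z(E)|$ over
semistable $E$.

\subsection{Kapranov's collection}

For $I=\{a_1>\dots>a_k\}\subset\Z$ write $\mu=I-\rho$, $|I|=\sum\mu_i$ and
$P_I=\Sigma^\mu S^\vee$. By \cite{Ka}, the $P_I$ with $I\subset[0,n-1]$ form a full
strong exceptional collection. They are the indecomposable projectives of a heart
$\cA$ of finite length, with injectives $P_I(-n)[D]$ and simples
\[
L_I=\Sigma^{\mu^T}Q^\vee[\,|I|\,].
\]
The $L_I$ also form a full exceptional collection, and $\Ext^m(L_I,L_J)=0$ unless
$m=|I|-|J|$.

Let $o_a=[\cO(a)]\in K(\PP^{n-1})$ and
$l_a=\sum_{j=0}^a(-1)^j\binom nj o_{a-j}$. By the Jacobi--Trudi formula there is an
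isometry $K(\Gr)\cong\wedge^kK(\PP^{n-1})$ taking $P_I$ to
$o_{a_1}\wedge\dots\wedge o_{a_k}$, and hence $L_I$ to
$l_{a_1}\wedge\dots\wedge l_{a_k}$.

The heart $\cA(1)$ has simples $L'_J=L_{J-1}(1)$ for $J\subset[1,n]$. Let $\cN$ be
the right orthogonal to the $P_J$ with $J\subset[1,n-1]$. It is generated by the
$L_I$ with $0\in I$, and also by the $L'_J$ with $n\in J$. For
$I',J\subset[1,n-1]$ we have
\begin{equation}\label{eq.shift}
L'_{I'\cup\{n\}}\cong L_{I'\cup\{0\}}[n-k],\qquad
L'_J\cong L_J\ \text{ modulo }\cN.
\end{equation}
The first follows from $\det Q^\vee=\cO(-1)$. The second holds because both sides
are dual to the same projectives.

\subsection{Hypergeometric central charges}

For $\beta\geq0$ let $F_\beta(t)$ be the $n$-fold convolution of $(1-e^{-t})^\beta$
on $[0,\infty)$, continued to $\Re t>0$. Inverting the Laplace transform gives
\begin{equation}\label{eq.F}
F_\beta(t)=\sum_{d\geq0}\Res_{s=-d}
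\Big(\frac{\Gamma(s)\Gamma(\beta+1)}{\Gamma(s+\beta+1)}\Big)^ne^{ts}.
\end{equation}
Define $F_\infty$ by the same formula with $\Gamma(s)^ne^{ts}$ in the residue. Then
$F_\beta(t+n\log\beta)\to F_\infty(t)$ locally uniformly as $\beta\to\infty$. For
$\beta\in[0,\infty]$ put
\[
Z^\beta_t(P_I)=\det\big(F_\beta^{(j-1)}(t+2\pi ia_i)\big)_{1\leq i,j\leq k}.
\]
Write the coefficient of $e^{ts}$ in the residue, at $s=x-d$, as $x^{-n}\kappa_d(x)$.
The Weyl character formula and the residue formula for $\int_\Gr$ give
\begin{equation}\label{eq.type}
Z_t(E)=\int_\Gr\Ch(E)\,e^{tH}A(e^{-t})
\end{equation}
for $Z=Z^\beta$, where
\[
A(q)=\pm\prod_{i<j}\frac{e^{2\pi ix_i}-e^{2\pi ix_j}}{x_i-x_j}
\sum_{d\in\Z_{\geq0}^k}q^{|d|}\prod_i\kappa_{d_i}(x_i)
\prod_{i<j}\frac{x_i-x_j-d_i+d_j}{x_i-x_j}.
\]
Up to constants, this is \eqref{eq.Z0} for $\beta=0$, and it is \eqref{eq.Zinf} for
$\beta=\infty$ by the Hori--Vafa formula \cite{BCK}; compare \cite[Section~6]{GGI}.
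Constants are harmless because $\C$ acts on stability conditions.

Call a family $Z_t$ \emph{of K\"ahler type} if it has the form \eqref{eq.type}, with
$A$ holomorphic near $0$ and the degree zero part of $A(0)$ nonzero. Then
$Z_t(E(1))=Z_{t+2\pi i}(E)$.

\begin{lem}\label{lem.values}
Assume $\beta=0$, or $k=2$ and $0\leq\beta<\infty$. Then $Z^\beta_t$ extends
continuously to $\Re t\geq0$, and the following hold.
\begin{enumerate}\itemsep=0pt
\item[(a)] For $0<\theta<2\pi$ we have $Z^\beta_{i\theta}(L_I)=m_Ie^{\pi i\phi_I}$,
where $m_I>0$ and
\[
\phi_I=\phi_0-\beta|I|-k\beta\theta/2\pi .
\]
Here $\phi_0$ depends only on $\beta$, and does so continuously.
\item[(b)] As $t\to0$, the numbers $Z^\beta_t(L_I)$ with $0\notin I$ tend to positive
multiples of $c\,e^{-\pi i\beta|I|}$, with $c\neq0$ independent of $I$. The same holds,
with another $c$, for $t^{-(n\beta+n-k)}Z^\beta_t(L_I)$ with $0\in I$. Convergence is
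uniform for bounded $\beta$.
\item[(c)] If $\beta\geq1$, then
$-\log m_I\leq C\beta\,(1+|\log\operatorname{dist}(\theta,2\pi\Z)|)$, with $C$
depending only on $n$.
\end{enumerate}
\end{lem}

\begin{proof}
The $d$th term of \eqref{eq.F} is $O(d^{-n(\beta+1)})$ on compact subsets of
$\Re t\geq0$. So derivatives of order at most $k-1\leq n-2$ extend, continuously in
$(\beta,t)$.

On the imaginary axis $(1-e^{-t})^\beta$ is periodic, and equals
$e^{i\beta(\pi-\theta)/2}(2\sin\frac\theta2)^\beta$ for $\theta\in[0,2\pi]$. The
alternating sum defining $l_a$ cuts each convolution factor down to this one period.
Hence the functional $o_a\mapsto F_\beta(i\theta+2\pi ia)$ takes $l_a$ to
\[
i^{n-1}e^{i\beta(n\pi-y)/2}h(y),\qquad y=\theta+2\pi a,
\]
where $h$ is the $n$-fold convolution of
$(2\sin\frac\theta2)^\beta\,1_{[0,2\pi]}$. This gives the formula in (a), with
$m_I=\det\big(h^{(j-1)}(\theta+2\pi a_i)\big)$.

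Such determinants, of size at most $k$, are positive whenever all the arguments lie in
$(0,2\pi n)$. For $\beta=0$, the function $h$ is a B-spline, and this is the
Schoenberg--Whitney theorem with repeated points \cite[Section~4.8]{Sch}. For $\beta>0$,
the logarithm of each factor has second derivative at most $-\beta/4$. So
$(\log h)''\leq-\beta/4n$ by \cite{BL}, and the $2\times2$ determinant is at least
$\frac{\pi\beta}{2n}h(y_1)h(y_2)$. This proves (a). For (c), also bound $h(y)$ from
below by integrating only near $(y/n,\dots,y/n)$.

The first claim in (b) is the case $\theta=0$ of this positivity. For the second,
$F_\beta(t)$ is $t^{n\beta+n-1}$ times a holomorphic unit near $0$. So the row for
$a_k=0$ is dominated by its last entry, whose cofactor is a determinant as above of size
$k-1$.
\end{proof}

\subsection{Gluing}

A \emph{flag} is a chain of admissible subcategories
$0=\cN_0\subset\dots\subset\cN_N=\D(\Gr)$, together with exceptional generators $E_i$ of
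$\cN_i/\cN_{i-1}$ and classes $e_i\in K(\cN_i)$ lifting $[E_i]$.

Take real numbers $\phi_i$. Call $\psi\in\mathbb R$ \emph{allowed} if it is at distance
at least $1/4N$ from every $\phi_i+\Z$. Shift each $E_i$ by the integer which moves
$\phi_i$ into $(\psi,\psi+1)$, and glue by recollement \cite[Section~1.4]{BBD}. The
result is a heart $\cA_\psi$ of finite length. Its simples $M_i$ are intermediate
extensions, with
\[
[M_i]=\pm e_i+\sum_{j<i}c_{ij}e_j .
\]
For a given flag only finitely many $c_{ij}$ occur. Indeed, $M_i$ is built by extending
across one $E_j$ at a time, and each step depends only on where a fixed bounded complex
of vector spaces is truncated.

\begin{lem}\label{lem.glue}
For each flag there are $\epsilon,C>0$ with the following property. Suppose that
$Z(e_i)=m_ie^{\pi i\phi_i}$ with $m_i>0$, and that $m_j\leq\epsilon m_i$ whenever
$c_{ij}\neq0$ for some allowed $\psi$. Then there is a stability condition $(Z,\cP)$
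with $\cP(\psi,\psi+1]=\cA_\psi$ for all allowed $\psi$. It varies continuously with the
$m_i$ and $\phi_i$, and its support constant for a fixed norm is at most $C/\min m_i$.
\end{lem}

\begin{proof}
For small $\epsilon$, each $Z(M_i)$ has modulus at least $m_i/2$ and phase in
$[\psi+1/8N,\psi+1-1/8N]$. So $Z$ defines a stability condition on $\cA_\psi$, with the
stated bound. If $\psi<\psi'<\psi+1$ then $\cA_{\psi'}$ is a tilt of $\cA_\psi$. Two
stability conditions with the same central charge coincide if their hearts are tilts of
a common heart \cite[Lemma~8.11]{BMS}, so the choice of $\psi$ is irrelevant. Continuity
holds because $\psi$ can be chosen locally constant.
\end{proof}

The next lemma applies equally to any subquotient $\cN_j/\cN_i$. Part (a) is in the
spirit of \cite{Ma}.

\begin{lem}\label{lem.ext}
\begin{enumerate}\itemsep=0pt
\item[(a)] Suppose that a full exceptional collection $\{E_i\}$ and phases $\phi_i$
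satisfy $\phi_j+m\geq\phi_i+1$ whenever $i\neq j$ and $\Ext^m(E_i,E_j)\neq0$. Take the
flag generated by the $E_i$ in any order, with $e_i=[E_i]$. Then $\cA_\psi$ is
independent of the order and all $c_{ij}$ vanish. For any masses, the stable objects are
the shifts of the $E_i$.
\item[(b)] If the $\phi_i$ are far enough apart, any given flag arises as in
\textup{(a)} from a mutation of its own exceptional collection.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Distinct shifted objects have Exts only in positive degrees, so they are the simples
of a heart. Every subset of them generates a Serre subcategory, so this is the glued
heart. In a nontrivial extension between two simples, the phase of the subobject is at
least that of the quotient. So there are no other stable objects.

(b) For $i=2,3,\dots$ mutate $E_i$ through the earlier objects to the position given by
its phase. This preserves the flag. All Exts then go from lower to much higher phase.
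\end{proof}

\section{Structure of the proof}\label{sec.struct}

The aim is to lift $Z^\beta$ over the half-plane $\Re t\geq0$. Section~\ref{sec.cols}
will supply a lift along its boundary. Frobenius descent gives a lift over the whole
half-plane for a central charge close to $Z^0$. The principle proved in this section then
allows the central charge to be deformed as long as its boundary values lift. In this way
we reach $Z^0$, and then every $Z^\beta$. Finally, uniform estimates give $\beta=\infty$.

I use Bridgeland's deformation theorem in the following form \cite{Br,Ba}. If $(Z,\cP)$
has support constant $C$, and $\|Z'-Z\|\leq\epsilon/C$ with $\epsilon$ small, then the
segment from $Z$ to $Z'$ lifts, and phases and logarithms of masses change by
$O(\epsilon)$. A lift over a connected set is determined by its value at one point.

\subsection{Maximum principle}

Fix a norm on $H^*(\Gr,\C)$ and put $\|E\|_t=\|\Ch(E)e^{tH}\|$.

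\begin{prop}\label{prop.sub}
Let $\sigma_t$ be a holomorphic family of stability conditions over an open subset of
$\C$. The logarithm $u(t)$ of its support constant for $\|\cdot\|_t$ is subharmonic.
\end{prop}

\begin{proof}
The deformation theorem shows that $u$ is continuous. Suppose that $v$ is harmonic near a
closed disc $B$, with $u\leq v$ on $\partial B$ but $u>v$ somewhere in $B$. For
$\epsilon>0$ consider
\[
\Theta(t,E)=\log\frac{\|E\|_t}{|Z_t(E)|}-v(t)+\epsilon|t|^2-\epsilon\log|Z_t(E)|
\]
on pairs with $t\in B$ and $E$ semistable for $\sigma_t$. By the support property,
$|Z_t(E)|$ is bounded below, and a maximizing sequence $(t_j,E_j)$ has bounded classes.
Pass to a subsequence with $t_j\to t$, for which the classes of the
$\sigma_t$-Harder--Narasimhan factors of $E_j$ are constant. The phases of these factors
differ by $o(1)$, so there is only one factor. Hence $\Theta$ attains its maximum at some
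$(t,E)$. For small $\epsilon$, the point $t$ is not on $\partial B$.

If $E$ were strictly semistable, some Jordan--H\"older factor would have smaller mass and
at least the same ratio $\|\cdot\|_t/|Z_t|$, and so would increase $\Theta$. Thus $E$ is
stable, and remains so near $t$. But $\Theta(\cdot,E)$ is strictly subharmonic there, and
cannot have a local maximum.
\end{proof}

\subsection{Continuity principle}

For $\gamma\in H^*(\Gr)$, write $Z_t(E\gamma)$ for \eqref{eq.type} with $\Ch(E)$ replaced
by $\Ch(E)\gamma$.

\begin{defn}
A lift $\sigma_t$ of a family of K\"ahler type is a \emph{large volume lift} if
$\sigma_t=\sigma_{t+2\pi i}\otimes\cO(1)$, skyscraper sheaves are stable for $\Re t\gg0$,
and for each $\gamma$ of positive degree
\begin{equation}\label{eq.LV}
\sup_{E\text{ semistable}}|Z_t(E\gamma)/Z_t(E)|\to0\qquad\text{as }\Re t\to\infty.
\end{equation}
\end{defn}

\begin{lem}\label{lem.LV}
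Let $Z^{[s]}$, $s\in[0,1]$, be a path of families of K\"ahler type. For some $T$, a large
volume lift of $Z^{[0]}$ extends to large volume lifts of all $Z^{[s]}$ over
$\Re t\geq T$, with uniformly bounded support constants for $\|\cdot\|_t$.
\end{lem}

\begin{proof}
By \eqref{eq.LV}, the support constant of the given lift is bounded for $\Re t\gg0$. Also
$Z^{[s]}_t(E)/Z^{[0]}_t(E)$ tends uniformly, on semistable objects, to a nonzero constant
$c_s$. The deformation theorem gives the lifts, and \eqref{eq.LV} persists.

Suppose $E$ is semistable with mass at most twice that of a point. By \eqref{eq.LV}, the
components of $\Ch(E)e^{tH}A$ of degree less than $D$ tend to zero. The lowest nonzero
component of $\Ch(E)$ is bounded below by integrality. So for $\Re t\gg0$ the class of $E$
is a multiple of the point class. Hence skyscraper sheaves meet no walls.
\end{proof}

Let $\Omega$ be the half-plane $\Re t\geq0$ with small open discs of equal radius removed
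around $2\pi i\Z$.

\begin{prop}\label{prop.cont}
Let $Z^{[s]}$ be as above, continuous on $[0,1]\times\Omega$ and holomorphic inside
$\Omega$. Suppose that $Z^{[0]}$ has a large volume lift over $\Omega$, whose boundary
values extend to a lift over $[0,1]\times\partial\Omega$. Then these extend to a
continuous family of large volume lifts over $[0,1]\times\Omega$.
\end{prop}

\begin{proof}
Lemma~\ref{lem.LV} deals with $\Re t\geq T$. The rest of $\Omega$ is compact modulo
$2\pi i$. Suppose the lift has been extended up to $s$. By uniqueness it is periodic, and
agrees with the given lifts on $\partial\Omega$ and on $\Re t=T$. So $u$ is periodic, and
Proposition~\ref{prop.sub} bounds it by its values on these two curves, independently of
$s$. The deformation theorem then extends the lift by a step of fixed length.
\end{proof}

\section{Frobenius descent}\label{sec.frob}

In this section the ground field is $\overline{\mathbb F}_p$. We take $p>D+1$, and large
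enough that the facts about Kapranov's collection continue to hold. Write
$\Fr\colon\Gr\to\Gr$ for Frobenius, and $H^*(\Gr)$ for the Chow ring with complex
coefficients.

Say that a bundle $\cV$ \emph{raises phases} if
$\cV\otimes\cP(\geq\phi)\subset\cP(\geq\phi)$ for all $\phi$. By adjunction, this holds
exactly when $\cV^\vee$ preserves each $\cP(\leq\phi)$. The property passes to tensor
products and summands. Suppose that $S^\vee$ raises phases. Then so do its exterior
powers, as $p>k$. So do all its symmetric powers, by induction using the Koszul resolution
\[
\cdots\to\wedge^2S^\vee\otimes\Sym^{m-2}S^\vee\to S^\vee\otimes\Sym^{m-1}S^\vee
\to\Sym^mS^\vee\to0 .
\]

\subsection{Large volume}

I recall the construction of \cite{Li,LLL}. On $\PP^M$ there is a continuous, periodic
family of stability conditions with central charges $-\int e^{-(b+ia)H}\mathrm{ch}$, for
$a>0$, in which points are stable of phase $1$. An object is semistable when its pullback
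to a power of an elliptic curve is semistable. For a fixed closed subvariety and $a\gg0$,
the objects with semistable pushforward define a stability condition.

Put $t=-2\pi i(b+ia)$. Two further properties come from the elliptic curve.
\begin{itemize}\itemsep=0pt
\item Multiplication by $m$ relates the parameters $t$ and $m^2t$. So the support property
gives $|\partial_tZ_t(E)|\leq C|Z_t(E)|/\Re t$ for semistable $E$ and $\Re t\geq1$.
\item Each $\cO(m)$ is semistable, because a Fourier--Mukai transform takes its pullback to
a point, and points are always stable \cite{FLZ}. Its phase lies in $[1-M,1]$, and
increases by $M$ as $m$ runs from $-\infty$ to $\infty$. So the limits are $1-M$ and $1$.
\end{itemize}
Let $\tau_t$, $\Re t\geq T$, be the family induced on $\Gr$ by the Pl\"ucker embedding. Its
central charge is of K\"ahler type with $A$ constant, by Grothendieck--Riemann--Roch.

\begin{prop}\label{prop.start}
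For $T$ large, $\tau_t$ is a large volume lift for which $S^\vee$ raises phases. For fixed
$t$,
\begin{equation}\label{eq.lines}
\liminf_{m\to\infty}\phi^-(\cO(m))\geq1,\qquad
\limsup_{m\to\infty}\phi^+(\cO(-m)[D])\leq1 .
\end{equation}
\end{prop}

\begin{proof}
For \eqref{eq.lines}, use a resolution of $\cO_\Gr$ by line bundles on $\PP^M$, and its
dual.

By the first property above, tensoring by a fixed $\cO(m)$ changes phases and logarithms
of masses by $o(1)$ as $\Re t\to\infty$. Any bundle $\cV$ is a summand of a long enough
truncation of a left resolution by sums of line bundles. For $S^\vee$ we may start this
resolution with $V^\vee\otimes\cO$. All the other terms are shifted by at least $1$, so
$S^\vee$ raises phases for $\Re t\gg0$.

Now let $E$ be semistable of phase $\phi$. Using both left and right resolutions, we see
that $E\otimes\cV$ has phases $\phi+o(1)$ and mass at most $C_\cV|Z_t(E)|$. So the
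functionals $\gamma\mapsto Z_t(E\gamma)/Z_t(E)$ are bounded, which gives the support
property for $K(\Gr)$. Any limit $r$ of them, as $\Re t\to\infty$, is real and nonnegative
on vector bundles, and equals $1$ on each $\cO(m)$.

Take $\kappa\in K(\Gr)$. For either sign, $\pm\kappa$ is the class of a bundle $\cV_\pm$
modulo line bundles. Then
\[
0\leq r\big(\Ch(\Fr^{e*}\cV_\pm)\big)=\rk\cV_\pm\pm\sum_{j>0}p^{ej}\,r(\Ch_j\kappa)
\qquad\text{for all }e .
\]
So $r$ vanishes in positive degrees, which is \eqref{eq.LV}.
\end{proof}

\subsection{Descent}

We need a form of Polishchuk's induction theorem \cite[Section~2.1]{Po}.

\begin{lem}\label{lem.induce}
Let $R\colon\cT'\to\cT$ be a conservative exact functor of compactly generated dg
categories, which preserves coproducts and has a left adjoint $L$. Let $\cP$ be a slicing
of the compact objects $\cT^c$. Suppose that $RL$ takes each $\cP(>\phi)$ into its closure
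under extensions and colimits. Then the $R^{-1}\cP(\phi)$ form a slicing of $R^{-1}\cT^c$.
\end{lem}

\begin{proof}
Take the t-structures generated by $\cP(>\phi)$ and by $L\cP(>\phi)$. Then $R$ is right
t-exact by hypothesis, and left t-exact by adjunction. Being conservative, it also detects
both halves of the t-structure. This gives the Hom vanishing, and the truncations of $E$
lift the Harder--Narasimhan filtration of $RE$.
\end{proof}

Let $\St_e=\Sigma^{(p^e-1)\rho}S^\vee$ be the bundle given by the $e$th Steinberg module,
and put $\St=\St_1$. Define
\[
\Phi(E)=\Fr^*E\otimes\St,\qquad\text{so that}\qquad\Phi^e(E)=\Fr^{e*}E\otimes\St_e .
\]

\begin{prop}\label{prop.descent}
Let $(Z,\cP)$ be a stability condition on $\Gr$ for which $S^\vee$ raises phases. Then
$(Z\circ\Phi,\Phi^{-1}\cP)$ is a stability condition with the same property.
\end{prop}

\begin{proof}
Write $\Gr=U/\GL_k$, where $U\subset\Hom(S,V)$ consists of the injective maps. The tangent
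bundle of $U$ descends to $W=S^\vee\otimes V$.

\emph{Step 1.} Consider equivariant quasi-coherent sheaves on $U$ with an equivariant flat
connection. Let $\cC$ be the part of their derived category with bounded $\cO$-coherent
cohomology. Forgetting the connection has a left adjoint, given by the sheaf of crystalline
differential operators. The associated monad has an exhaustive filtration with quotients
$\Sym^mW\otimes-$, and these raise phases. By Lemma~\ref{lem.induce}, $\cP$ induces a
slicing of $\cC$.

\emph{Step 2.} The Lie algebra $\mathfrak{gl}_k$ acts on such a sheaf both through the
equivariant structure and through the connection. The difference is an $\cO$-linear,
horizontal action. So the Harish-Chandra centre acts on the identity functor, and $\cC$ is
a direct sum of blocks indexed by central characters $\chi_\lambda$. Let $\cC_{\St}$ be the
block for the character $\chi_{-\rho}$ of the Steinberg module. It inherits a slicing.

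Tensoring by a representation with weights $\nu$ takes $\cC_{\St}$ into the blocks for the
$\chi_{-\rho+\nu}$, see \cite[Section~6.1]{BMR}. Since the dot action fixes $-\rho$, we
have $\chi_{-\rho+\nu}=\chi_{-\rho}$ exactly when $p$ divides $\nu$. Now consider
\[
0\to\Fr^*S^\vee\to\Sym^pS^\vee\to C\to0 .
\]
All weights of the first term are divisible by $p$, and no weight of $C$ is. So this
sequence splits after tensoring with any $M\in\cC_{\St}$. Thus $\Fr^*S^\vee\otimes M$ is a
summand of $\Sym^pS^\vee\otimes M$, and
\begin{equation}\label{eq.key}
\Fr^*S^\vee\text{ raises phases on }\cC_{\St}.
\end{equation}

\emph{Step 3.} By Cartier descent, connections with zero $p$-curvature correspond to
$\GL_k$-equivariant sheaves on the Frobenius twist of $U$, on which the Frobenius kernel
acts trivially. For this kernel, the Steinberg module is projective, and is the only simple
module with character $\chi_{-\rho}$ \cite{Ja}. So the connections in our block with zero
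$p$-curvature are precisely the $\Phi(E)$.

This gives a functor $i_*\colon\D(\Gr)\to\cC_{\St}$ lifting $\Phi$. It has a left adjoint
$i^*$, and $i_*i^*M$ is the Koszul complex of the $p$-curvature, with
$\wedge^j\Fr^*W\otimes M$ in degree $-j$. By \eqref{eq.key}, $i_*i^*$ preserves each
$\cP(>\phi)$. The image of $i^*$ generates, since $E$ is a summand of $i^*i_*E$. So
Lemma~\ref{lem.induce} applies to the ind-completion of $i_*$, and $\Phi^{-1}\cP$ is a
slicing.

The support property holds because $\Phi$ is injective on $K(\Gr)$. Finally
$\Phi(S^\vee\otimes E)=\Fr^*S^\vee\otimes\Phi(E)$, so $S^\vee$ raises phases by
\eqref{eq.key}.
\end{proof}

We may therefore iterate. For $\Re t\geq0$ let $\tau^{(e)}_t$ be obtained from
$\tau_{T+p^et}$ by $e$ descents, with its central charge divided by $p^{e(D+\binom k2)}$.

\begin{prop}\label{prop.approx}
Each $\tau^{(e)}$ is a large volume lift. As $e\to\infty$, the central charges converge to
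a nonzero multiple of $Z^0$. For any $\delta>0$ and $e\gg0$, the slicing of
$\tau^{(e)}_{\pi i}$ satisfies $\cA\subset\cP[1-\delta,1+\delta]$.
\end{prop}

\begin{proof}
Periodicity and \eqref{eq.LV} are inherited from $\tau$. If $E$ is a Jordan--H\"older
factor of a point, then $\Phi^e(E)$ is a subquotient of an extension of stable points. So
it is a sheaf of finite length, and hence so is $E$. Thus points are stable.

Put $q=p^e$. Then $\Fr^{e*}$ multiplies Chern roots by $q$, and
\[
\Ch(\St_e)=\prod_{i<j}\frac{e^{2\pi iqx_i}-e^{2\pi iqx_j}}{e^{2\pi ix_i}-e^{2\pi ix_j}} .
\]
Substituting $x/q$ for $x$ in the integral shows that the central charge is of K\"ahler
type, with a constant class $A$ which converges to a multiple of that in \eqref{eq.Z0}.

The Steinberg module is a polynomial tilting module \cite{Ja}. As $p>k$, it is a summand of
a tensor power of $S^\vee$, so $\St_e$ raises phases. Also
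$\St_e\cong\St_e^\vee((q-1)(k-1))$. Put $m=(q-1)/2$. The phases of $E$ for
$\tau^{(e)}_{\pi i}$ are those of $\Phi^e(E)(m)$ for $\tau_{T+\pi i}$, and for the latter
\[
\phi^-\big(\Phi^e(\cO)(m)\big)\geq\phi^-(\cO(m)),\qquad
\phi^+\big(\Phi^e(\cO(-k))(m)\big)\leq\phi^+(\cO(-m-k)).
\]
So by \eqref{eq.lines}, $\tau^{(e)}_{\pi i}$ has $\phi^-(\cO)\geq1-\delta$ and
$\phi^+(\cO(-k)[D])\leq1+\delta$ for $e\gg0$.

Each projective $P_I$ is a summand of a tensor power of $S^\vee$, so lies in
$\cP(\geq1-\delta)$. Each injective $P_I(-n)[D]$ is a summand of some
$S^{\otimes j}(-k)[D]$, so lies in $\cP(\leq1+\delta)$. Taking projective and injective
resolutions gives the last claim.
\end{proof}

\section{Stability conditions on a half-plane}\label{sec.half}

\subsection{The boundary}

The next lemma holds over $\C$ and over $\overline{\mathbb F}_p$.

\begin{lem}\label{lem.boundary}
Let $\beta$ range over $[0,B]$, where $B=0$ or $k=2$. For small $\epsilon>0$, the $Z^\beta$
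have a continuous periodic lift over the union of the segments $\ell_m$ and the punctured
half-discs of radius $\epsilon$ around $2\pi i\Z$. On $\ell_0$ the stable objects are the
shifts of the $L_I$, with phases $\phi_I$. Near $0$ the support constant is
$O(|t|^{-(n\beta+n-k)})$.
\end{lem}

\begin{proof}
On $\ell_0$ apply Lemma~\ref{lem.ext}(a) with the phases of Lemma~\ref{lem.values}(a), and
extend by periodicity. On $\ell_1$ the object $L'_J$ then has phase
$\phi_0-\beta|J|-k\beta\theta/2\pi$.

On the half-disc at $0$, take a flag generated by the $L_I$ in which those with $0\in I$
come first. Continue the phases from $\ell_0$. By Lemma~\ref{lem.values}(b), the first group
is much lighter than the second. Within each group, the differences of phases stay close to
their values on $\ell_0$. So for allowed $\psi$, the glued hearts on $\cN$ and on
$\D(\Gr)/\cN$ have shifts of the $L_I$ as simples, and $c_{IJ}=0$ within each group. Thus
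Lemma~\ref{lem.glue} applies.

On arrival at $\ell_1$, the phases in the first group have dropped by $n\beta+n-k$, and the
others are unchanged, up to small errors. By \eqref{eq.shift}, these are the phases of the
$L'_J$ up to small errors. They agree exactly once we take $[L'_J]$ as the lifted classes,
because the central charges agree. So both constructions give the same hearts $\cA_\psi$.
\end{proof}

\subsection{The interior}

\begin{thm}\label{thm.half}
Over $\C$, the family $Z^0$ has a large volume lift $\sigma^0$ over
$\{\Re t\geq0\}-2\pi i\Z$, which extends that of Lemma~\ref{lem.boundary}, and for which
$S^\vee$ raises phases. If $k=2$, it extends to a continuous family of large volume lifts
$\sigma^\beta$ of $Z^\beta$, $0\leq\beta<\infty$, again extending those of
Lemma~\ref{lem.boundary}.
\end{thm}

\begin{proof}
First work over $\overline{\mathbb F}_p$. Use the action of $\C$ to arrange that the central
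charges of the $\tau^{(e)}$ converge to $Z^0$, with phase $1$ moved to $\phi_0$. Now
$\partial\Omega$ is compact modulo $2\pi i$. So for $e\gg0$, the lift of
Lemma~\ref{lem.boundary} deforms over $\partial\Omega$ along the straight path from $Z^0$ to
the central charge of $\tau^{(e)}$. At $t=\pi i$ the result has heart $\cA$, and so equals
$\tau^{(e)}_{\pi i}$ by Proposition~\ref{prop.approx}. Hence it equals $\tau^{(e)}$ on all of
$\partial\Omega$. Proposition~\ref{prop.cont}, applied to the reversed path, gives $\sigma^0$.

On any compact connected set containing $\pi i$, uniqueness of lifts shows that
$\tau^{(e)}\to\sigma^0$. Raising phases is a closed condition, so $S^\vee$ raises phases for
$\sigma^0$.

To pass to characteristic zero, consider $\Gr$ over the Witt vectors of
$\overline{\mathbb F}_p$. An algebraic closure of their fraction field is isomorphic to $\C$.
I use the following facts on stability conditions over this base, from
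\cite[Sections~20--22]{BLM}. They satisfy the deformation theorem, and restrict to both
geometric fibres. Stability and lower bounds on phases pass from the special fibre of an
object to its generic fibre. After a finite extension, a semistable object on the generic
fibre has a model with semistable special fibre.

By the last fact, the support constant over the base is that of the special fibre. So
restriction to the special fibre has the path lifting property. The heart $\cA$ is the module
category of an algebra which is finite and free over the base, so $\sigma^0_{\pi i}$ extends
over the base. Hence so does the whole family, its domain being simply connected.

Restrict to the generic fibre. The facts above preserve \eqref{eq.LV}, the raising of phases,
and the stability of points, using homogeneity of $\Gr$. On $\ell_m$ the $L_I(m)$ remain
stable, so the family there is the one from Lemma~\ref{lem.boundary}. This also gives
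periodicity.

The last claim follows from Proposition~\ref{prop.cont} and Lemma~\ref{lem.boundary}, applied
over $\C$.
\end{proof}

\section{Groupoid action}\label{sec.groupoid}

\begin{thm}\label{thm.flop}
The central charges $Z^0_t\circ\pi_*$ lift to an equivariant holomorphic map
$\widetilde\cM\to\Stab(\cD_+)$, with the properties stated in Theorem~\ref{key.flop}.
\end{thm}

\begin{proof}
The monad $\pi_*\pi^*$ is tensoring by $\Sym(S^\vee\otimes V)$, whose graded pieces raise
phases for $\sigma^0_t$. So Lemma~\ref{lem.induce} gives a slicing on the complexes on $X_+$
with proper support. These decompose according to their support in the affinization of $X_+$,
and $\cD_+$ is the summand at the origin. As $\pi_*$ identifies $K(\cD_+)$ with $K(\Gr)$, we
obtain a periodic family of stability conditions $\sigma^+_t$ on $\cD_+$, for $\Re t\geq0$ and
$t\notin2\pi i\Z$. Points are stable for $\Re t\gg0$.

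For $t=i\theta\in\ell_m$, the objects of phase $\phi_0$ form a heart, namely the nilpotent
modules over the endomorphism algebra of $\bigoplus\pi^*P_I$, where $I\subset[m,m+n-1]$. By the
proof of Lemma~\ref{lem.values}, the simple module at $P_I$ has mass
\begin{equation}\label{eq.mass}
\det\big(h^{(j-1)}(\theta+2\pi a_i)\big).
\end{equation}

Replacing $(S,V)$ by $(S^\vee,V^\vee)$ gives a family $\sigma^-_{t'}$ on $\cD_-$. This replaces
each index $a$ of $P_I$ by $k-1-a$. Put
\[
t'=2\pi i(n-k+1)-t .
\]
For $t\in\ell_m$, the heart of $\sigma^-_{t'}$ is then defined by the same $P_I$, and each
argument $y$ in \eqref{eq.mass} is replaced by $2\pi n-y$. Since $h(2\pi n-y)=h(y)$, the masses
agree. So $\Psi^m\sigma^+_t=\sigma^-_{t'}$ on $\ell_m$.

Thus $(\Psi^m)^{-1}\sigma^-_{t'}$ continues $\sigma^+_t$ across $\ell_m$ to the left half-plane.
Its central charge is polynomial in $t$, and so is still $Z^0_t\circ\pi_*$.

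The space $\widetilde\cM$ is a tree of half-planes glued along copies of the $\ell_m$. Repeating
the continuation defines a continuous lift of a holomorphic central charge on all of it, and such
a lift is holomorphic. By construction, crossing $\ell_m$ acts by $\Psi^m$, and translation by
$2\pi i$ acts by a line bundle. These paths generate the fundamental groupoid, which proves
equivariance.
\end{proof}

\begin{rem}
The coordinate $t$ can be read off from $\sigma_t$, since the ratio of the central charges of a
line and a point is a nonconstant affine function of $t$. The third puncture cannot be filled in:
by Lemma~\ref{lem.values}(b), the $\binom{n-1}{k-1}$ stable objects $L_I$ with $0\in I$ become
massless there.
\end{rem}

\section{Quantum cohomology}\label{sec.quantum}

Now let $k=2$ with $n$ odd. To take the limit $\beta\to\infty$, I first describe $\sigma^\beta$
along one horizontal line. The maximum principle then gives uniform bounds everywhere.

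\subsection{Asymptotics}

Fix $\theta_0\in(0,2\pi)$, and take $t$ with $\Im t=\theta_0$ and $\Re t\geq0$. For $a\in\Z/n$ put
\[
y_a=e^{-(t+2\pi ia)/n},\qquad r=|y_a|\in(0,1],\qquad w_a=\log(1-y_a),
\]
and put $w_I=w_a+w_c$ for $I=\{a,c\}$. As $n$ is odd, the numbers $y_a+y_c$ are distinct for
distinct $I$. So, excluding finitely many $\theta_0$, we may assume the following.
\begin{itemize}\itemsep=0pt
\item The $|\arg y_a|$ are distinct and less than $\pi$.
\item The $y_a+y_c$ have distinct real parts and distinct imaginary parts.
\item The $w_I$ are distinct for every $r$, and have distinct real parts at $r=1$.
\end{itemize}
Write $a\prec c$ if $|\arg y_a|<|\arg y_c|$. Then $\Re(w_c-w_a)$ is positive, and increases with
$r$, because $\Re\frac1{1-y}=\frac12+\frac{1-r^2}{2|1-y|^2}$. Order pairs partially, by comparing
their smaller elements and their larger elements.

\begin{lem}\label{lem.asymp}
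Let $R$ be large, and $\beta$ large in terms of $R$. For $R/\beta\leq r\leq1$,
\[
\log Z^\beta_t(L_I)=n\beta\,w_I+g_\beta(t)+O(1).
\]
Here the logarithm is continued from the phases $\phi_I$ at $r=1$, the function $g_\beta$ is
independent of $I$, and $\Re g_\beta=O(\log\beta r)$. The implied constants are independent of $R$
and $\beta$.
\end{lem}

\begin{proof}
Put $b=\beta+1$. Define $G_j$ like $F_\beta$, but with $j$ of the convolution factors multiplied by
$e^{-t}$. This multiplies the Laplace transform by $(s/(s+b))^j$. So
\[
G_j'=G_{j+1}'+bG_{j+1},\qquad G_0=F_\beta,\qquad G_n=e^{-t}G_0 .
\]
Let $\Pi$ be the cyclic shift matrix. For each $a\in\Z$, the vector
$Y(o_a)=\big(y_0^{-j}G_j(t+2\pi ia)\big)_{0\leq j<n}$ then solves
\[
Y'=\big(b\,y_0\Pi(1-y_0\Pi)^{-1}+B(y_0)\big)Y ,
\]
where $B$ is smooth for $0\leq r\leq1$ and independent of $\beta$, with
$B(0)=\operatorname{diag}(j/n)$. The assignment $o_a\mapsto Y(o_a)$ is linear on $K(\PP^{n-1})$.

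The leading matrix has constant eigenvectors $v_a=(e^{-2\pi iaj/n})_j$. Its eigenvalues
$by_a/(1-y_a)=nb\,w_a'$ are separated by a multiple of $\beta r$. So a gauge transformation
$1+O(1/\beta r)$ makes the system diagonal, with entries $nb\,w_a'+\frac{n-1}{2n}+O(r)$, up to an
error whose integral is $O(1/R)$. The monotonicity of $\Re(w_c-w_a)$ is the dichotomy condition in
Levinson's theorem \cite[Chapter~3, Theorem~8.1]{CL}. We obtain a basis of solutions
\[
Y_a=\exp\big(n\beta w_a+\tfrac{n-1}{2n}t+O(1)\big)\,\big(v_a+O(1/R)\big).
\]

Choose the integers $a$ with $|\theta_0+2\pi a|<n\pi$, and expand $Y(o_a)$ in this basis. I claim
that the $Y_a$ term dominates throughout. Consider the two ends of the interval.

At $r=1$, the entries of $Y(l_c)$ are integrals over a slice of $[0,2\pi]^n$, as in
Lemma~\ref{lem.values}. The common factor in their integrands has constant phase, and concentrates
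at the diagonal point as $\beta\to\infty$. So $Y(l_c)$ is asymptotically parallel to $v_c$, with
size $\exp(n\beta\Re w_c+O(\log\beta))$. Now $o_a=\sum_c\chi(o_c,o_a)l_c$ is $\pm l_a$ plus terms
with $c\prec a$, reading indices modulo $n$. So $Y(o_a)$ is asymptotically parallel to $v_a$.

At $r=R/\beta$, let $\beta\to\infty$. The entries of $Y(o_a)$ converge to rescaled derivatives of
$F_\infty$, which is a Meijer $G$-function with
\[
F_\infty(t)\sim\mathrm{const}\cdot y^{(1-n)/2}e^{-ny},\qquad y=e^{-t/n}\to\infty,\quad|\arg y|<\pi .
\]
So $Y(o_a)$ is again nearly parallel to $v_a$, with size comparable to $R^{(1-n)/2}|e^{n\beta w_a}|$.

By monotonicity, the terms with $c\succ a$ are controlled by their relative size at the first end,
and those with $c\prec a$ by their relative size at the second. This proves the claim, and shows that
the leading coefficients for different $a$ have bounded ratios.

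The same estimate follows for $Y(l_a)$, by the triangular change of basis. By the differential
equation, the derivative of the first entry is nearly $by_a/(1-y_a)$ times that entry. Taking
$2\times2$ determinants gives the formula. The branches agree at $r=1$, where
$n\Im w_I/\pi=\mathrm{const}-|I|$.
\end{proof}

\subsection{Mutations}

\begin{prop}\label{prop.track}
For $R$ and $\beta$ as above, and $R/\beta\leq r\leq1$, the stability condition $\sigma^\beta_t$ is
given by Lemma~\ref{lem.glue}. The flag is one of a finite list independent of $R$ and $\beta$, each
obtained from Kapranov's collection by mutations. In particular, the logarithm of the support constant
for a fixed norm is at most $C\beta r$.
\end{prop}

\begin{proof}
There are finitely many values of $r$ at which two of the $\Re w_I$ are equal. Between these values
they order the pairs totally, refining the partial order. I construct flags whose classes $e_i$ are the
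$[L_I]$ in this order. Away from the ties, Lemma~\ref{lem.asymp} shows that Lemma~\ref{lem.glue}
applies. This includes small $r$, since there the real parts of the $n\beta w_I$ are separated by a
multiple of $\beta r\geq R$. The first flag is generated by the $L_I$ themselves, and gives
$\sigma^\beta_t$ at $r=1$ by Lemma~\ref{lem.ext}(a).

At a tie, consider a block of tied pairs, and the corresponding subquotient of the flag. The pairs in
the block are incomparable. I claim that their classes are orthogonal in the subquotient.

The Euler form is unimodular on the span of any subset of the $l_c$. So we may choose
$\delta_a\in l_a+\langle l_c\colon c\prec a\rangle$ with $\chi(\delta_a,l_c)=0$ for $c\prec a$. The
wedge products $\delta_I$ differ from $[L_I]$ by smaller pairs. Expanding the determinant shows that
$\chi(\delta_I,\delta_J)=0$ unless $I\preceq J$. Hence the $\delta_I$ in the block are left orthogonal
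to all earlier classes, and so compute the Euler form of the subquotient. They are also orthogonal to
one another, which proves the claim.

It follows that the exceptional collection of the subquotient has classes $\pm[L_I]$, and that mutation
does not change these. Near the tie, the phases in the block differ by multiples of $\beta$, because the
$w_I$ are distinct. So by Lemma~\ref{lem.ext}(b), the glued heart on the subquotient is generated by
shifts of a fixed mutated collection, and $c_{IJ}=0$ within the block. Thus Lemma~\ref{lem.glue} applies
across the tie. Take the next flag to be generated by this collection in the new order. By
Lemma~\ref{lem.ext}(a), it gives the same hearts near the tie.

We have built a continuous lift which agrees with $\sigma^\beta$ at $r=1$, and hence everywhere. The
bound follows from Lemmas~\ref{lem.glue} and~\ref{lem.asymp}.
\end{proof}

\subsection{The limit}

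\begin{thm}\label{thm.fano}
As $\beta\to\infty$, the families $\sigma^\beta_{t+n\log\beta}$ converge, locally uniformly on $\C$, to a
large volume lift of $Z^\infty$. It has the properties stated in Theorem~\ref{key.fano}.
\end{thm}

\begin{proof}
Let $u_\beta(t)$ be the logarithm of the support constant of $\sigma^\beta_{t+n\log\beta}$ for
$\|\cdot\|_t$. It is periodic and subharmonic on $\Re t>-n\log\beta$. On a horizontal strip, passing to
a fixed norm changes it by $O(\log(2+|t|))$. We have three upper bounds, with constants independent of
large $\beta$.
\begin{enumerate}\itemsep=0pt
\item[(1)] $u_\beta\leq C$ for $\Re t\geq T$. Indeed, the shifted central charges form a compact path of
K\"ahler type for $\beta\in[1,\infty]$. The lifts given by Lemma~\ref{lem.LV} agree with ours by
uniqueness.
\item[(2)] $u_\beta\leq C\beta$ on the line $\Re t=1-n\log\beta$. Indeed, $u_\beta$ is bounded at
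$+\infty$, and has at worst logarithmic singularities on the boundary by Lemma~\ref{lem.boundary}. So it
is at most the Poisson integral of its boundary values, and Lemma~\ref{lem.values}(c) bounds this.
\item[(3)] $u_\beta\leq Ce^{-\Re t/n}$ for $\Im t\in\theta_0+2\pi\Z$ and $\Re t\leq\xi$, where
$\xi=-n\log R$. This is Proposition~\ref{prop.track}.
\end{enumerate}
Let $M_\beta$ be the maximum of $\max(u_\beta,0)$ on $\Re t=\xi$. Consider the rectangle
\[
1-n\log\beta\leq\Re t\leq\xi,\qquad\theta_0\leq\Im t\leq\theta_0+2\pi,
\]
and let $\omega$ be the harmonic measure of its right edge. The harmonic function
$v=\Re e^{-(t-i\theta_0-i\pi)/n}$ is at least $\cos(\pi/n)\,e^{-\Re t/n}$ there, and $\cos(\pi/n)>0$
since $n\geq3$. So (2) and (3) give
\begin{equation}\label{eq.barrier}
u_\beta\leq C'v+M_\beta\,\omega
\end{equation}
on the rectangle. There is an absolute constant $L$ such that $\omega\leq1/2$ for $\Re t\leq\xi-L$. Apply
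the maximum principle between $\Re t=\xi-L$ and $\Re t=T$, using (1) and \eqref{eq.barrier}. This gives
$M_\beta\leq C''+M_\beta/2$, so $M_\beta$ is bounded. Therefore $u_\beta$ is bounded above on each compact
set, uniformly for large $\beta$.

The central charges converge to $Z^\infty$, so the deformation theorem now gives the limit. It is a large
volume lift, as in (1). This proves (a) and (b) of Theorem~\ref{key.fano}.

For (c), take $\Im t=\theta_0$ and $\Re t\leq\xi$. The limit is glued from the last flag of
Proposition~\ref{prop.track}. By Lemma~\ref{lem.asymp}, the phases are
\[
-\frac n\pi\Im\big(e^{-t/n}(\zeta^{-a}+\zeta^{-c})\big)+O(1),\qquad\zeta=e^{2\pi i/n},
\]
up to a common term. These move infinitely far apart as $\Re t\to-\infty$, and Lemma~\ref{lem.ext} gives
the claim.
\end{proof}

\begin{rem}
The condition $k=2$ gave positivity in Lemma~\ref{lem.values} for $\beta>0$. Oddness of $n$ was needed only
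to separate the exponents $\zeta^a+\zeta^c$. I do not know whether Theorem~\ref{key.fano} holds without
these conditions.
\end{rem}

\begin{rem}
For $n=7$, the $21$ exponents form three orbits under multiplication by $\zeta$. Up to normalization, their
seventh powers are the three conifold points of the SKMS in \cite{Do}. By the quantum Lefschetz principle,
the periods of the Calabi--Yau section of $\Gr(2,7)$ are integral transforms of $Z^\infty$. To answer the
question of \cite{Do} by this route, one would need to lift these transforms to stability conditions. That
step remains open.
\end{rem}

\end{document}
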